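# Higher uniformity of divisor functions in intervals of optimal length

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $L=\log X$, $e(t)=e^{2\pi it}$ and $\theta_k=k\log k-k+1$. For $k\ge2$ and $0<\gamma<1$ let
$$\tau_k^*(n)=\gamma^{1-k}\sum_{m\mid n,\ m\le X^\gamma}\tau_{k-1}(m).$$

**Previous results.** For $\gamma<1/(5k)$, Wang [Wa] proved that $\tau_k-\tau_k^*$ is orthogonal to all polynomial phases in almost all intervals of length $H\ge\exp(C\sqrt{L\log L})$. For nilsequences, with a different approximant, the known range is $H\ge X^\varepsilon$ [MRSTT]. With no phase at all, Sun [S] evaluated the sum of $\tau_k$ over almost all intervals of length $H\ge L^{\theta_k+\varepsilon}$.

For the Liouville function $\lambda$, the known ranges are $H\ge X^\varepsilon$ for nilsequences and $H\ge\exp(L^{5/8+\varepsilon})$ for polynomial phases [MRTTZ]. For linear phases, Pilatte [P] reached $H\ge\exp(L^{2/5+\varepsilon})$, improving on [MRT] and [W1]. From GRH, Walsh [W2] deduced the range $H\ge L^{\psi(X)}$ with $\psi(X)\to\infty$, again for linear phases. No fixed power of $L$ had been reached, even under GRH.

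**New results.** A nilmanifold $G/\Gamma$ is the quotient of a connected, simply connected nilpotent Lie group by a lattice. For $w:\mathbb R\to G$, write $\deg w\le d$ if $\log w$ is a polynomial of degree at most $d$. Fix $G/\Gamma$, a continuous $F:G/\Gamma\to\mathbb C$, $d\ge1$ and $\varepsilon>0$.

**Theorem 1.** Fix $k\ge 2$ and $0<\gamma<1$. For $L^{\theta_k+\varepsilon}\le H\le X$,
$$\int_X^{2X}\sup_{\deg w\le d}\Big|\sum_{x<n\le x+H}(\tau_k(n)-\tau_k^*(n))F(w(n)\Gamma)\Big|\,dx=o(XHL^{k-1}).$$
The exponent $\theta_k$ is optimal: if $\gamma<1/k$, $F=1$ and $1\le H\le L^{\theta_k-\varepsilon}$, the integral is $\gg XHL^{k-1}$.

Polynomial phases are the case $G/\Gamma=\mathbb R/\mathbb Z$, $F=e$. Note that $\theta_2=0.386\ldots$.

**Theorem 2.** For $L^\varepsilon\le H\le X$,
$$\int_X^{2X}\sup_{\deg w\le d}\Big|\sum_{x<n\le x+H}\lambda(n)F(w(n)\Gamma)\Big|\,dx=o(XH).$$

**Corollary 3.** The logarithmically averaged Chowla and Sarnak conjectures hold.

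All three results rely on the following recent theorem.

**Theorem Z** (OpenAI [O]). No Dirichlet $L$-function has a zero with $\Re s>7/8$.

This is the only input taken from a preprint. It also follows from the proof of GRH for Dirichlet $L$-functions described in [B]. We use it only at (6.3), where any fixed zero-free half-plane $\Re s>1-c$ would suffice.

**Method.** Let $U$ denote normalised convolution with the primes in $(P,2P]$. Proposition 11 shows that $Ug$ is locally uniform when $P$ and the interval length are large powers of $L$. Its plan is Walsh's [W2]: lift the local phases to longer intervals, then descend using expansion. The lifting argument in §5 is new, and it applies to nilsequences.

Proposition 8 is the step that reaches small powers of $L$. It shows that $U$ behaves like a normal operator on local nilsequences, so that uniformity of $U^\ell g$ in long intervals implies uniformity of $Ug$ in short ones. This is an analogue of the amplification by powers of a prime polynomial in [MR]. Lemmas 6 and 7 follow ideas of [MRTTZ].

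## 2. The phase space

Objects may depend on $X$ unless they are called fixed, and implied constants depend only on fixed data. We let $X\to\infty$ along an arbitrary sequence and pass to subsequences freely. As the sequence is arbitrary, the resulting $o(1)$ estimates are uniform.

Fix $\theta>0$ and let $\Delta\asymp L^\theta/X$. Put $d^*x=dx/x$ and
$$I_x=(x,e^\Delta x],\qquad \mathbb A_xg=\frac1\Delta\sum_{n\in I_x}\frac{g(n)}n,\qquad \|g\|_r^r=\sum_n\frac{|g(n)|^r}n .$$
We call $I_x$ a *window*. We have $\int\mathbb A_x|g|\,d^*x=\|g\|_1$. A *scale* is a number $Y=XL^{O(1)}$, and $g$ *lives at scale* $Y$ if it is supported on $n\asymp Y$.

The letter $P$ always satisfies $\log P\asymp\log L$. Let $\mathcal P$ be the set of primes in $(P,2P]$ and $N=|\mathcal P|$. Let $\mathbb E_p$ be the average over $\mathcal P$ with weights proportional to $1/p$. Define
$$U_rg(n)=r1_{r\mid n}\,g(n/r),\qquad U=\mathbb E_pU_p.$$
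Then $\|U_rg\|_1=\|g\|_1$.

**Polynomial maps.** Identify $G$ with its Lie algebra. Let $G^{(0)}=G^{(1)}=G\supset G^{(2)}\supset\cdots$ be the lower central series, and choose a rational basis passing through it. After multiplying the basis by a suitable integer, the group law is given by polynomials with integer coefficients, and the integer points lie in $\Gamma$.

Let $\mathcal G$ be the group, under pointwise multiplication, of maps $w(t)=\sum_i\zeta_it^i$ with $\zeta_i\in G^{(\lceil i/d\rceil)}$. It contains every map of degree at most $d$. It is invariant under affine changes of $t$ and under automorphisms of $G$. Let $\Lambda\subset\mathcal G$ be the lattice of maps with integer coefficients. Put $\delta_rw(t)=w(rt)$ and $\Lambda_r=\delta_r^{-1}\Lambda$.

If $q\rho$ has integer coefficients, the coset $\rho\Lambda$ depends only on those coefficients modulo $q^C$, where $C=C(G)$. Indeed, the coefficients of $\rho^{-1}\rho'$ are integer polynomials in those of $\rho,\rho'$ which vanish when $\rho=\rho'$. In particular,
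$$(\delta_a\rho)\Lambda\ \text{ and }\ \rho(a)\Gamma\ \text{ have period }q^C\text{ in }a\in\mathbb Z.\tag{2.1}$$

**Points.** Let $\Omega=\mathbb R_{>0}\times\mathcal G/\Lambda$, with fibre $\Omega_x$ over $x$. For $v=(x,w\Lambda)$ and $v'\in\Omega_x$ put
$$F_v(n)=F(w(n)\Gamma),\quad S_g(v)=\mathbb A_x(gF_v),\quad [v,v']=\mathbb A_x(F_v\overline{F_{v'}}),\quad D_rv=(x/r,(\delta_rw)\Lambda).$$
Then $D_rD_s=D_{rs}$ and
$$S_{U_rg}=S_g\circ D_r.\tag{2.2}$$

For $b\in\mathcal G$ let $b^x(t)=b((t/x-1)/\Delta)$. The action $b\cdot(x,w\Lambda)=(x,b^xw\Lambda)$ commutes with every $D_r$. Normalise Haar measure on $\Omega_x$ so that $b\mapsto b\cdot v$ locally preserves measure, and use $d^*x$ on the base. Each $D_r$ is then a finite covering map that locally preserves measure.

Fix a compact symmetric neighbourhood $B$ of $1$ in $\mathcal G$, so small that every element of $B^4$ has coordinates of absolute value less than $1$ on $[0,1]$. A *cell* is a set $Bv$. For $V\subset\Omega$, let $\operatorname{cov}V$ be the least $K$ such that every fibre of $V$ is covered by $K$ cells.

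**Lemma 4.** There is a fixed $C$ for which the following hold.

(a) If $(r,s)=1$ and $D_sv=D_rv'$, there is exactly one $z$ with $D_rz=v$ and $D_sz=v'$.

(b) If $\Delta x\ge C$, no $b\in B^4\setminus\{1\}$ fixes a point of $\Omega_x$. Hence $D_r$ is injective on each cell in $\Omega_x$ if $\Delta x\ge Cr$.

(c) If $\Delta x\ge4CP^2$ and $V\subset\Omega_x$, then $D_q$ is injective on $V$ for all but at most $(\operatorname{cov}V)^2$ primes $q\in\mathcal P$.

*Proof.* (a) Clearly $\Lambda_r\cap\Lambda_s=\Lambda$. The index $[\Lambda_r:\Lambda]$ is the Jacobian of $\delta_r$, a fixed power of $r$, so $\Lambda_r\Lambda_s=\Lambda_{rs}$. Thus a coset of $\Lambda_r$ and a coset of $\Lambda_s$ inside one coset of $\Lambda_{rs}$ meet in exactly one coset of $\Lambda$.

(b) Suppose $w^{-1}b^xw\in\Lambda$. Take $j$ maximal such that $b$ has values in $G^{(j)}$. Modulo $G^{(j+1)}$ we have $w^{-1}b^xw=b^x$. The coordinates of this reduction are integer polynomials of bounded degree and of absolute value less than $1$ on $[x,x+\Delta x]$. So they vanish, contradicting the choice of $j$.

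(c) A failure for $q$, between covering cells $Bv_1$ and $Bv_2$, gives $b\in B^2$ with $bv_1\ne v_2$ and $D_q(bv_1)=D_qv_2$. Suppose a second prime $q'$ fails for the same pair, with element $b'$. Applying $D_{qq'}$ and (b) gives $b=b'$. Then (a) gives $bv_1=v_2$, a contradiction. ∎

## 3. Equidistribution

In this section $\Delta x\to\infty$. Let $G'\le G$ be a connected rational subgroup, and let $w\in\mathcal G$ take values in $G'$. Call $w$ *$M$-irrational* in $G'$ at $x$ if there is no pair $(\xi,c)$ such that:

- $\xi$ is a linear form with integer coefficients of size at most $M$, restricting to a nonzero homomorphism $G'\to\mathbb R$;
- $c\in\mathbb Z[t]$ has degree at most $d\dim G$, and $|\xi\circ w-c|\le M$ on $I_x$.

The equidistribution theorem of Green and Tao [GT2, Theorem 2.9] gives the following. Let $w$ be $M$-irrational with $M\to\infty$, and let $\Gamma'$ be a fixed subgroup of finite index in $G'\cap\Gamma$. Then $w(n)\Gamma'$ becomes equidistributed in $G'/\Gamma'$ along any arithmetic progression in $I_x$ with $\gg\Delta x$ terms.

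Suppose instead that $(\xi,c)$ exists for a fixed $M$. Take $j$ maximal with $\xi(G'\cap G^{(j)})\ne0$, and a rational $\zeta$ in this subgroup with $\xi(\zeta)=1$. Then $\xi\circ w$ has degree at most $jd$. So does $c$, since $a=\xi\circ w-c$ is bounded on a long interval. Taking $b^x=a\zeta$ and $\rho=c\zeta$ gives
$$w=b^xw'\rho\qquad(b,w',\rho\in\mathcal G).\tag{3.1}$$
Here $b$ has bounded coefficients, $\rho$ has bounded denominators, and $w'$ takes values in $G'\cap\ker\xi$.

Iterating along a subsequence, every $w\in\mathcal G$ has a factorisation (3.1) in which $w'$ is $M$-irrational in a fixed $G'$, with $M\to\infty$. Let $q$ be a fixed period of $\rho(n)\Gamma$, and choose $\Gamma'$ fixing all these points. For fixed continuous $\Phi$ and $v=(x,w\Lambda)$, splitting $I_x$ into progressions gives
$$\mathbb A_x\Phi_v=\int_0^1\mathbb E_{a\bmod q}\int_{G'/\Gamma'}\Phi(b(s)h\rho(a)\Gamma)\,dh\,ds+o(1).\tag{3.2}$$

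Call $(x,w\Lambda)$ *$M$-generic* if $\dim G=1$, or if $w$ is $M$-irrational in $G$ at $x$. A family of points is *generic* if all its members are $M$-generic for some $M\to\infty$.

Moving $x$ by $O(1)$ preserves genericity, and $S_g(x,w\Lambda)$ depends on $x$ only through $I_x\cap\mathbb Z$. We may therefore choose near-maximisers $w=w_x$ of $|S_g|$ to depend only on $I_x\cap\mathbb Z$.

**Lemma 5.** Let $\Delta x\ge P^3$ and $v\in\Omega_x$.

(a) Fix $M$. If $v$ is $M$-generic, so is $D_pv$ for all but $O_M(1)$ primes $p\in\mathcal P$. If $D_pv$ is $M$-generic, so is $v$.

(b) For fixed continuous $\Phi$, we have $\mathbb E_p|\mathbb A_{x/p}\Phi_{D_pv}-\mathbb A_x\Phi_v|=o(1)$.

*Proof.* (a) The second claim is immediate. We prove the first for irrationality in any $G'$. Suppose $p\ne p'$ both fail with the same $\xi$. Then $\xi\circ w$ is within $M$ of both $c(t/p)$ and $c'(t/p')$ on $I_x$, with $c,c'\in\mathbb Z[t]$. A nonconstant element of $\mathbb Z[t/pp']$ of bounded degree has supremum $\gg\Delta x/P^2$ on $I_x$. So the difference is constant and $c(t/p)\in\mathbb Z[t]$, a contradiction.

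(b) Factorise $w$ as above. By the proof of (a), for all but $o(N)$ primes $\delta_pw=b^{x/p}(\delta_pw')(\delta_p\rho)$ is a factorisation with the same $G'$. Multiplication by $p$ permutes the residues modulo $q$, so (3.2) has the same main term. ∎

Call $(G,\Gamma,F)$ *primitive* if $F$ is smooth, $|F|\le1$, the centre $Z(G)$ is one-dimensional, and $F(zu)=\chi(z)F(u)$ for a nontrivial character $\chi$ of $Z(G)$.

For $v=(x,w\Lambda)$ with a chosen representative $w$, let $\mathcal L_M(v)$ be the set of points $b\cdot(x,\phi(w)\rho\Lambda)$. Here $b$ has coefficients of size at most $M$, $\rho$ has a common denominator at most $M$, and $\phi$ is a rational automorphism of $G$ of height at most $M$. Then $\operatorname{cov}\mathcal L_M(v)=O_M(1)$. For a prime $q>M$, using the representative $\delta_qw$,
$$\mathcal L_M(D_qv)\subset D_q\mathcal L_M(v).\tag{3.3}$$
To see this, replace $\rho$ by $\delta_{\bar q}\rho$, where $\bar q$ inverts $q$ modulo the period in (2.1).

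**Lemma 6.** Fix primitive data and $\eta>0$. There is a fixed $M$ with the following property. If $X,\Delta x\ge M$, if $v,v'\in\Omega_x$ are $M$-generic, and if $|[v,v']|\ge\eta$, then $v'\in\mathcal L_M(v)$.

*Proof.* Otherwise take counterexamples with $M\to\infty$. Factorise the pair of representatives in $G\times G$, obtaining a subgroup $G'$. By (3.2) for $F\otimes\overline F$, the character $\chi\otimes\overline\chi$ is trivial on $G'\cap Z(G)^2$.

If $\dim G=1$, this puts $G'$ inside the diagonal. If $\dim G\ge2$, genericity forces both projections $G'\to G$ to be onto. Their kernels are then connected normal subgroups of $G$ not containing $Z(G)$, and so are trivial.

In both cases $G'$ lies in the graph of a fixed rational automorphism. Comparing the two components of (3.1) gives $v'\in\mathcal L_{O(1)}(v)$, a contradiction. ∎

A *field at scale* $Y$ is a measurable family of finite sums
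$$E_x=\sum_ic_i(x)F_{v_i(x)},\qquad v_i(x)\in\Omega_x,\qquad \sum_i|c_i(x)|=O(1),$$
which vanishes unless $x\asymp Y$. It is *generic* if its points $v_i(x)$ are. Put
$$\langle E,E'\rangle=\int\mathbb A_x(E_x\overline{E'_x})\,d^*x,\qquad \|E\|^2=\langle E,E\rangle,\qquad g[E]=\int\mathbb A_x(gE_x)\,d^*x.$$
We have $g[E]\ll\|g\|_1$. Say that $g$ *correlates* if $|g[E]|\gg1$ along a subsequence for some generic field $E$.

**Lemma 7.** Let $f$ live at scale $Y$, with $\Delta Y\to\infty$ and $\|f\|_1\ll1$. Suppose $\int\sup_{v\in\Omega_x}|S_f(v)|\,d^*x\not\to0$. Then, after dividing $\Delta$ by a fixed integer, $f$ correlates for some fixed primitive data and some $d$.

*Proof.* Consider all $G,\Gamma,F,d$, and all fixed integer divisions of $\Delta$, for which
$$\int\sup_{\alpha\in\mathbb R,\ v\in\Omega_x}|\mathbb A_x(f\,e(\alpha\,\cdot)F_v)|\,d^*x\not\to0.$$
Choose one with $\dim G$ minimal. If $G$ is trivial, the data $(\mathbb R,\mathbb Z,e)$ work.

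Otherwise, by uniform approximation, we may assume that $F$ is smooth, $|F|\le 1$, and $F$ has a central character $\chi$. The identity component of $\ker\chi$ is trivial, or we could pass to the quotient. So the data are primitive, and $e(\alpha n)$ can be absorbed into $w$ through the centre.

Fix $M$ and $J$. If $v$ is not $M$-generic, apply (3.1) once. Cut $I_x$ into $J$ windows with parameter $\Delta/J$, and into residue classes modulo the period of $\rho$. Detect the classes by additive characters. On each piece
$$F_v(n)=F(b(s)w'(n)\rho(a)\Gamma)+O_M(1/J),$$
with $s$ and $a$ constant. These main terms come from compact families of functions on finitely many nilmanifolds of smaller dimension. By minimality, such $v$ contribute $o(1)+O_M(1/J)$ to the integral. Let $J\to\infty$, and then let $M\to\infty$ slowly. ∎

In §§4–7 the primitive data are fixed.

## 4. From short windows to long windows

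A function $g$ living at scale $Y$ is *tame* if $\|g\|_1\ll1$ and there is a fixed $C$ such that every field $E$ at scale $Y$ satisfies
$$|g[E]|\le C\|E\|+o(1).$$

**Proposition 8.** Let $g$ be tame at scale $Y$, with $\Delta Y\ge P^4$. If $Ug$ correlates, then so does $U^\ell g$ for every fixed $\ell\ge1$.

*Proof.* Define $(DE)_x=\mathbb E_p\sum_ic_i(px)F_{D_pv_i(px)}$. By (2.2), $(Ug)[E]=g[DE]$. Convexity and Lemma 5(b) for $G\times G$ give $\|DE\|\le\|E\|+o(1)$. By Lemma 5(a), if $E$ is generic then $DE$ differs from a generic field by a field of norm $o(1)$.

Take limits along a nonprincipal ultrafilter containing the subsequence on which $Ug$ correlates. Let $\mathcal H_j$ be the Hilbert space obtained from the generic fields at scale $YP^j$ with the form $\lim\langle\cdot,\cdot\rangle$. Then $D:\mathcal H_{j+1}\to\mathcal H_j$ is a contraction. By tameness there is $u\in\mathcal H_0$ with
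$$\lim(U^jg)[E]=\langle E,D^{*j}u\rangle\qquad(j\ge0).$$
By hypothesis $D^*u\ne0$.

We claim that for generic fields $E,E'$ at scale $YP^j$, $j\ge1$,
$$|\langle DE,DE'\rangle|\le C(E')\,\|D^*E\|\tag{4.1}$$
in these Hilbert spaces, with $C(E')$ independent of $E$. By continuity and density it then follows that $D^*h=0$ implies $Dh=0$, for $h\in\mathcal H_j$. So $D^{*(j+1)}u=0$ would give
$$\|D^{*j}u\|^2=\langle DD^{*j}u,D^{*(j-1)}u\rangle=0,$$
and the proposition follows by induction.

To prove (4.1), fix $\eta>0$ and take $M$ from Lemma 6. Consider $y\asymp YP^{j+1}$. An *atom* of $E$ is a pair $a=(p,v)$ with $v=v_i(y/p)$. Its coefficient $c_a$ is $c_i(y/p)$ times the weight of $p$ in $\mathbb E_p$. Put $\mu(a)=|c_a|$ and $\mathcal L_a=\mathcal L_M(v)$. Define atoms $a'=(q,v')$, coefficients $c'_{a'}$ and $\mu'$ for $E'$ likewise. Each prime carries mass $O(1/N)$.

For each $a'=(q,v')$ we shall choose a *lift* $z_{a'}$, meaning a point with $D_qz_{a'}=v'$. Set $\widetilde E_y=\sum_{a'}c'_{a'}F_{z_{a'}}$. This field is generic by Lemma 5(a), and $\|\widetilde E\|\le C(E')$ whichever lifts are chosen. Changing variables,
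$$\langle DE,DE'\rangle-\langle E,D\widetilde E\rangle=\int\sum_{a,a'}c_a\overline{c'_{a'}}\Big([D_qv,D_qD_pz_{a'}]-[v,D_pz_{a'}]\Big)\,d^*y.\tag{4.2}$$

*Choice of lifts.* For each lift $z$ of $a'$ let
$$\mathcal N(z)=\{a=(p,v):\ p\ne q,\ D_pz\in\mathcal L_a\}.$$
Choose $z_{a'}$ to maximise $\mu(\mathcal N(z))$, and let $\mathcal N_{a'}=\bigcup_z\mathcal N(z)\setminus\mathcal N(z_{a'})$.

Say that $a$ and $a_2=(p_2,v_2)$ *conflict* at $a'$ if $a\in\mathcal N(z)$ and $a_2\in\mathcal N(z_2)$ for distinct lifts $z,z_2$. In that case Lemma 4(a) shows that $D_{pp_2}z$ and $D_{pp_2}z_2$ are distinct. They lie in $D_{p_2}\mathcal L_a\cup D_p\mathcal L_{a_2}$ and have the same image under $D_q$. By Lemma 4(c), a given pair $a,a_2$ therefore conflicts for only $O_M(1)$ primes $q$.

By maximality, each $a\in\mathcal N_{a'}$ conflicts at $a'$ with a set of mass at least $\mu(\mathcal N_{a'})$. Hence
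$$\sum_{a'}\mu'(a')\,\mu(\mathcal N_{a'})^2\ll_M1/N.$$

*Estimating (4.2).* At a cost $o(1)$ we may discard the pairs with $a\in\mathcal N_{a'}$ or $p=q$. By Lemma 5(a) we may also discard those for which $D_qv$ or $D_pv'$ is not $M$-generic. Two cases remain.

Suppose $D_pz_{a'}\in\mathcal L_a$. Lemma 5(b), applied to a finite net of the elements $b$ defining $\mathcal L_a$, gives
$$\mathbb E_q\sup_{v_1\in\mathcal L_a}\big|[D_qv,D_qv_1]-[v,v_1]\big|=o(1).$$
So these pairs contribute $o(1)$.

Suppose that no lift $z$ has $D_pz\in\mathcal L_a$. The point $D_pz_{a'}$ is $M$-generic, because its image $D_pv'$ under $D_q$ is. Lemma 6 therefore gives $|[v,D_pz_{a'}]|<\eta$. Also $|[D_qv,D_pv']|<\eta$. Otherwise Lemma 6 and (3.3) would give $D_pv'\in D_q\mathcal L_a$, and Lemma 4(a) would supply a lift of the excluded kind.

Thus (4.2) is $O_{E,E'}(\eta)+o(1)$. Since $|\langle E,D\widetilde E\rangle|\le C(E')\|D^*E\|$ in the limit, letting $\eta\to0$ proves (4.1). ∎

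## 5. Lifting through many scales

In this section $P\ge L^{30}$ and $Q=\lfloor\sqrt N\rfloor$. For $V\subset\Omega$ let
$$\mathcal RV=\{z:\ D_pz\in V\text{ for at least }N/L^2\text{ primes }p\in\mathcal P\}.$$
A *flag* over $y$ is a pair $a=(p,v)$ with $p\in\mathcal P$ and $v\in V\cap\Omega_{y/p}$. A point $z\in\Omega_y$ *carries* $a$ if $D_pz=v$. The flags carried by one point have distinct primes.

**Lemma 9.** Let $0\le j\le L$. Suppose that $\operatorname{cov}V\le L^{3j+2}$ and that $V$ lies over $\{x:\Delta x\ge P^{j+30}\}$. Then any finite set of flags over $y$ can be ordered, and each flag $a$ assigned a carrier $\pi(a)$, so that:

(i) the later flags that share with $a$ a carrier other than $\pi(a)$ involve fewer than $Q$ primes;

(ii) each $z$ carries at most $Q$ flags $a$ with $\pi(a)\ne z$.

*Proof.* Part (ii) follows by applying (i) to the earliest such flag. For (i) it suffices, by induction, to find a suitable first flag. Suppose there is none. Then for every flag $a$ and carrier $z$ of $a$, the other flags sharing with $a$ a carrier different from $z$ involve at least $Q$ primes.

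Put $n=10+\lfloor j/3\rfloor$. From a fixed flag $a_1$ with carrier $z_0$, build walks
$$z_0,\ a_1,\ z_1,\ a_2,\ \dots,\ z_n,\ a_{n+1},\qquad a_i=(p_i,v_i),$$
in which each $z_i$ carries its neighbours, $z_i\ne z_{i-1}$, and the $p_i$ are distinct. At least $(Q-n)^n$ sequences of primes occur.

For squarefree $r$ we claim that
$$D_rz_n=D_rz_0\iff p_1\cdots p_n\mid r.\tag{5.1}$$
The backward implication holds because $D_{p_i}z_i=D_{p_i}z_{i-1}$. Conversely, suppose $D_rz_n=D_rz_0$ and $p_i\nmid r$. Put $s=\operatorname{lcm}(r,p_1\cdots p_n)/p_i$. Then $D_sz_{i-1}=D_sz_0=D_sz_n=D_sz_i$, and Lemma 4(a) gives $z_i=z_{i-1}$, a contradiction.

Suppose two walks end with the same prime $p$, and with $v_{n+1},v'_{n+1}$ in the same cell. Let $r$ be the least common multiple of their other primes, so that $r\le(2P)^{2n}\le P^{j+21}$. Then $D_rv_{n+1}=D_{rp}z_0=D_rv'_{n+1}$, so $v_{n+1}=v'_{n+1}$ by Lemma 4(b). Applying (5.1) to multiples of $p$ shows that the two walks use the same set of primes.

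Hence $(Q-n)^n\le n!\,NL^{3j+2}$. This gives $Q\le2L^{10}N^{1/10}$, which is false. ∎

A *system* on a Borel set $V$ is a family of Borel sets $V_p\subset V$, for $p\in\mathcal P$, with $D_p$ injective on $V_p$. Its *norm* is the norm on $L^2(\Omega)$ of the contraction
$$Th=\frac1N\sum_p1_{V_p}\cdot(h\circ D_p).$$

**Proposition 10.** Let $A\subset\Omega$ be Borel, lie over $\{\Delta x\ge P^{30}\}$, and have $\operatorname{cov}A=O(1)$. For $j\le L$:

(a) $\operatorname{cov}\mathcal R^jA\le L^{3j+1}$;

(b) if $A$ has a system of norm $\gg1$, then $\mathcal R^jA\ne\emptyset$.

*Proof.* Let $\Pi=\prod_{p\in\mathcal P}p$. We apply Lemma 9 separately to each finite set
$$\mathcal A_u=\{\text{flags }(p,v):\ D_{\Pi/p}v=u\},\qquad u\in\Omega.$$
All carriers of these flags lie in $D_\Pi^{-1}(u)$. The choices are finite, so they can be made Borel in $u$. Summing over the fibre of a map $D_r$ above $u$, and then integrating in $u$, gives the integral upstairs.

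(a) Suppose $V=\mathcal R^jA$ has $K=\operatorname{cov}V\le L^{3j+1}$, and fix $y$. Over each $y/p$, enlarge the covering cells $Bv$ to $B^2v$, and call the union $V^+$. Then $\operatorname{cov}V^+\ll K$, and $B\mathcal RV\subset\mathcal RV^+$ over $y$.

Apply Lemma 9 to $V^+$. By (ii), each point of $\mathcal RV^+\cap\Omega_y$ equals $\pi(a)$ for at least $N/(2L^2)$ flags. So at most $2L^2|\mathcal A_u|/N$ such points lie above $u$. Integrating over $u\in\Omega_{y/\Pi}$ shows that $\mathcal RV^+\cap\Omega_y$ has measure $O(L^2K)$.

A maximal disjoint family of cells $Bz$ with $z\in\mathcal RV\cap\Omega_y$ therefore has $O(L^2K)$ members. The corresponding sets $B^2z$ cover $\mathcal RV\cap\Omega_y$. Thus $\operatorname{cov}\mathcal RV\ll L^2K$, and (a) follows by induction.

(b) Suppose $V=\mathcal R^jA$ has a system with operator $T$. Define a system on $\mathcal RV$, with operator $T'$, by
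$$V'_p=\{z\in\mathcal RV:\ D_pz\in V,\ \pi(p,D_pz)=z\}.$$
It suffices to show that $\|T'\|^2\ge\|T\|^2-2L^{-2}$, since $L$ such losses total $o(1)$.

Let $h\ge0$ be supported on $V$, with $\|h\|=1$. Expanding the square and using Lemma 4(a),
$$\|T^*h\|^2\le\frac1N+\frac1{N^2}\sum_{p\ne q}\int(1_{V_q}h)(D_pz)\,(1_{V_p}h)(D_qz)\,dz.\tag{5.2}$$
Form a graph on $\mathcal A_u$ by joining $(p,v)$ to $(q,v')$ when $p\ne q$, $v\in V_q$, $v'\in V_p$ and $D_qv=D_pv'$. Each edge has a unique common carrier. Each flag has at most one neighbour with a given prime, by the injectivity in the definition of a system.

The sum in (5.2) is the integral over $u$ of the adjacency form of this graph, evaluated at $(p,v)\mapsto h(v)$. Also $\int\sum_{\mathcal A_u}h(v)^2\,du=N$. Split the edges $\{a,a'\}$, with carrier $z$, into three classes.

- Edges with $\pi(a)=\pi(a')=z\in\mathcal RV$ contribute at most $\|T'h\|^2$ to (5.2).
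- Edges with $\pi(a)=\pi(a')=z\notin\mathcal RV$ form a graph of maximum degree at most $N/L^2$. They contribute at most $L^{-2}$.
- In the remaining graph, each flag has at most $2Q$ later neighbours, by (i) and (ii), and at most $N$ neighbours in all. By Schur's test its adjacency matrix has norm at most $2\sqrt{2QN}$. These edges contribute $O(N^{-1/4})$.

So $\|T^*h\|^2\le\|T'\|^2+2L^{-2}$, as required. ∎

## 6. Uniformity in long windows

Put
$$W_1=\exp(\sqrt{\log L}),\qquad W_2=\exp((\log L)^2),\qquad W_3=X^{1/(\log L)^3}.$$
Write $n=n_{\le W}\,n_{>W}$, according to the size of the prime factors. Call $g$ *balanced* if
$$\sum_{n\le t}\frac{g(n)}n\,c(n_{\le W_2})=o(1),$$
uniformly in $t$ and in functions $c$ with $|c|\le1$.

**Proposition 11.** For each fixed $C_1$ there is $C_0=C_0(G,d,C_1)$ with the following property. Let $P\ge L^{C_0}$ and $\Delta Y\ge P^{30}$. Let $g$ be tame at scale $Y$ and balanced, with $\|g\|_2\le L^{C_1}$. Then $Ug$ does not correlate.

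*Proof.* Suppose that it does.

**Step 1: a system of large norm.** Tameness gives, for measurable $\mathcal Y$ of $d^*x$-measure $|\mathcal Y|$,
$$\int_{\mathcal Y}\sup_{v\in\Omega_x}|S_g(v)|\,d^*x\ll|\mathcal Y|^{1/2}+o(1).\tag{6.1}$$
By (2.2) the same holds for $Ug$. So there are a fixed $\eta>0$, a set $\mathcal X$ of $x\asymp YP$ with $|\mathcal X|\ge\eta$, and generic points $v_x=(x,w_x\Lambda)$ with
$$|S_{Ug}(v_x)|\ge2\eta,\qquad \mathbb A_x|Ug|\le1/\eta\qquad(x\in\mathcal X).$$
We take $w_x$ to depend only on $I_x\cap\mathbb Z$. After shrinking $B$, we have $|S_{Ug}|\ge\eta$ on $A=\bigcup_{x\in\mathcal X}Bv_x$.

By (2.2), (6.1) and Lemma 5(a), there is a set of pairs $(x,p)$, of measure $\gg1$, on which the points $D_pv_x$ are generic and $|S_g(D_pv_x)|\ge\eta$. In each fibre $\Omega_y$, select among these points a maximal family whose correlations $|[v,v']|$ are pairwise at most $1/K$. Let $\mathcal Y$ be the set of $y$ where the family has at least $K$ members. Test $g$ against the field formed from $K$ of them, with suitable unimodular coefficients. This gives
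$$K\eta|\mathcal Y|\ll(K|\mathcal Y|)^{1/2}+o(1).$$
For large fixed $K$, the pairs with $x/p\notin\mathcal Y$ therefore still have measure $\gg1$.

Let $V$ be the union of the cells $BD_pv_x$ over these pairs. By maximality and Lemma 6, $\operatorname{cov}V=O(1)$. Take the system on $A$ all of whose sets equal $A$, as Lemma 4(b) permits. It satisfies $\langle T1_V,1_A\rangle\gg1$, and $V$ and $A$ have measure $O(1)$. So its norm is $\gg1$.

**Step 2: the structure of a high lift.** Let $\epsilon>0$ be small in terms of $G$ and $d$. Constants in exponents $O(\epsilon)$ will depend only on $G$ and $d$. Take $C_0\ge1/\epsilon$ and $m=\lceil L/(\epsilon\log P)\rceil$. By Proposition 10(b) there is $z=(y,w\Lambda)\in\mathcal R^{2m}A$. Choose $w$ with $w(0)$ bounded.

Let $\widetilde A=\{(e^sx,w'\Lambda):(x,w'\Lambda)\in A,\ |s|\le X^{-2}\}$. Only $O(1)$ maps $w_x$ contribute to each fibre, so $\operatorname{cov}\widetilde A=O(1)$. These shifts commute with $D_p$, so $\mathcal R^m\widetilde A$ contains the same shifts of $\mathcal R^mA$.

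At least $(N/L^2)^m/m!$ integers $r\in[P^m,(2P)^m]$ satisfy $D_rz\in\mathcal R^mA$. Pigeonhole $\log r$ into an interval of length $X^{-2}$, and then use $\operatorname{cov}\mathcal R^m\widetilde A\le L^{3m+1}$. We obtain $R\in[P^m,(2P)^m]$ and $R^{1-O(\epsilon)}$ integers $r\in[R,2R]$, including some $r_0$, with
$$\delta_rw=\beta_r\,(\delta_{r_0}w)\,\rho_r,\qquad \rho_r\in\Lambda.\tag{6.2}$$
Here $\beta_r=b_r^x$ with $b_r\in B^2$ and $x=y/R\ge R^{1/2}$.

Call a map *$x$-small* if its $t^i$ coefficient has size at most $R^{O(\epsilon)}x^{-i}$ for every $i$. This property is preserved by products. Since $1/\Delta\le X\le R^\epsilon$, each $\beta_r$ is $x$-small. Evaluating (6.2) at $0$ leaves $R^{O(\epsilon)}$ possibilities for $\rho_r(0)$. Pigeonholing and changing $r_0$, we may assume (6.2) holds with $\beta_r$ $x$-small and $\beta_r(0)=\rho_r(0)=1$.

We prove by induction on $i\ge1$ that $w=\Theta w'\rho$, where $\Theta$ is $y$-small, $w'$ is divisible by $t^i$, $\rho(0)=1$, and $\rho\in\Lambda_q$ for some $q\le R^{O(\epsilon)}$. For $i=1$ take $\Theta=w(0)$. Given such a decomposition, (6.2) becomes
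$$\rho'=(\delta_{r_0}w')^{-1}\,\beta'^{-1}\,\delta_rw',$$
where $\rho'=(\delta_{r_0}\rho)\rho_r(\delta_r\rho)^{-1}$ lies in $\Lambda_q$, and $\beta'=(\delta_r\Theta)^{-1}\beta_r\,\delta_{r_0}\Theta$ is $x$-small with $\beta'(0)=1$.

Let $\zeta$ be the $t^i$ coefficient of $w'$. The Baker–Campbell–Hausdorff formula gives
$$\rho'\equiv-\beta'+(r^i-r_0^i)\zeta t^i\pmod{t^{i+1}}.$$
So for each coordinate $\alpha$ of $q^i\zeta$, the number $(r^i-r_0^i)\alpha$ is within $R^{O(\epsilon)}x^{-i}$ of an integer for all our $r$.

Weyl's inequality gives $1\le h\le R^{O(\epsilon)}$ and $\alpha'\equiv h\alpha\pmod 1$ with $|\alpha'|\le R^{O(\epsilon)-i}$. The nearest integer to $(r^i-r_0^i)\alpha'$ takes only $R^{O(\epsilon)}$ values. Two of our $r$ at distance at least $R^{1-O(\epsilon)}$ therefore share it, and so $|\alpha'|\le R^{O(\epsilon)}(xR)^{-i}$.

Thus $\zeta=\zeta'+\zeta''$, with $|\zeta'|\le R^{O(\epsilon)}y^{-i}$ and $\zeta''$ rational of denominator $R^{O(\epsilon)}$. Replacing $\Theta$ by $\Theta\cdot(\zeta't^i)$ and $\rho$ by $(\zeta''t^i)\cdot\rho$ completes the induction.

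Rescaling $\Theta$, we conclude that $w(t)=\Theta(t/y)\rho(t)$, where $\Theta$ has coefficients of size at most $R^{O(\epsilon)}$. From now on $q\le R^{O(\epsilon)}$ denotes a period for $\rho$ as in (2.1).

**Step 3: descent.** Put $\mathcal O(x,a)=(x,\Theta(\cdot/x)(\delta_a\rho)\Lambda)$. Then $z=\mathcal O(y,1)$ and $D_p\mathcal O(x,a)=\mathcal O(x/p,ap)$. We work on $\mathbb R_{>0}\times(\mathbb Z/q\mathbb Z)^\times$, with $d^*x$ times probability measure.

Choose $\sigma=R^{-O(\epsilon)}\le X^{-2}$ so small that $F(\Theta(e^st)u)=F(\Theta(t)u)+O(1/X)$ for $|s|\le\sigma$, $t\in[1/2,2]$ and $u\in G/\Gamma$. Define
$$\mathcal Mh(x,a)=\mathbb E_p1_{p\nmid q}\frac1{2\sigma}\int_{-\sigma}^\sigma h(e^sx/p,ap)\,ds,\qquad \mathcal M_0h(x)=\int\mathbb E_a\,h(x/s,a)\,\psi(s)\,d^*s.$$
Here $\psi$ is the probability density on $(P,2P]$ proportional to $1/\log s$. It is bounded and has bounded variation.

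By Theorem Z, the logarithmic derivative of $L(s,\chi)$ is $O(\log(q(|s|+2)))$ for $\Re s\ge0.9$, away from the pole. Perron's formula then gives, with an absolute $c_0>0$,
$$\mathbb E_p\,\chi(p)p^{-it}=1_{\chi=\chi_0}\int s^{-it}\psi(s)\,d^*s+O\big(P^{-c_0}\log^2(q(|t|+2))\big).\tag{6.3}$$
The Fourier multiplier of $\mathcal M$ is the left side times $\sin(\sigma t)/(\sigma t)$. That of $\mathcal M_0$ is the main term, which is $O(1/(1+|t|))$. For $|t|\le P/\sigma$ the logarithm in (6.3) is $O(L)$. For larger $t$ both multipliers are $O(1/P)$. So, for $C_0$ large and an absolute $c\in(0,1/2)$,
$$\|\mathcal M-\mathcal M_0\|_{L^2\to L^2}\le P^{-c}.\tag{6.4}$$

Let $Z'_{2m}=\{(y,1)\}$, and for $j<2m$ let
$$Z'_j=\{(x/p,ap):\ (x,a)\in Z'_{j+1},\ p\in\mathcal P,\ p\nmid q,\ \mathcal O(x/p,ap)\in\mathcal R^jA\}.$$
Let $Z_j$ be the $\sigma$-neighbourhood of $Z'_j$ in the variable $\log x$. At most $L$ primes of $\mathcal P$ divide $q$, so $\mathcal M1_{Z_j}\ge L^{-2}/8$ on $Z_{j+1}$.

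If $|Z_j|\le L^{-3}$, then $\mathcal M_01_{Z_j}\ll L^{-3}$, and (6.4) gives
$$|Z_{j+1}|\le256L^4P^{-2c}|Z_j|\le P^{-c}|Z_j|.$$
But $|Z_{2m}|\ge\sigma/q=R^{-O(\epsilon)}>P^{-2cm}$ for small $\epsilon$. Therefore
$$|Z_0|>L^{-3}.\tag{6.5}$$

**Step 4: the contradiction.** Let $u_0=S_g\circ\mathcal O$ and $u_1=S_{Ug}\circ\mathcal O$. Then $\|u_0\|_{L^2}\ll\|g\|_2$.

Shifting $\log x$ by at most $\sigma$ changes the nilsequence by $O(1/X)$, and changes the window only within distance $1$ of its endpoints. Since $\|Ug\|_2\le\sqrt{2P}\|g\|_2$, the function $\sup_{|s|\le\sigma}|u_1(e^sx,a)-u_1(x,a)|$ has $L^2$ norm $O(\|g\|_2/P)$.

We have $|u_1|\ge\eta$ on $Z'_0$, and the primes dividing $q$ have total weight $O(L/N)$. Hence (2.2) and (6.4) give
$$\eta\le|\mathcal M_0u_0|+\mathcal E\ \text{ on }Z_0,\qquad\text{where }\|\mathcal E\|_{L^2}\ll P^{-c}\|g\|_2.\tag{6.6}$$

Unfolding the definitions,
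$$\mathcal M_0u_0(x)=\frac1\Delta\int_1^{e^\Delta}\sum_n\frac{g(n)}n\,\psi(xt/n)\,c_t(n)\,d^*t,\qquad c_t(n)=\mathbb E_aF(\Theta(t)\rho(an)\Gamma).$$
The function $c_t(n)$ depends only on $\gcd(n,q)$. It equals $c_t(n_{\le W_2})$ unless a prime above $W_2$ divides $\gcd(n,q)$. By Cauchy–Schwarz, the exceptional $n$ contribute $O(\|g\|_2(L/W_2)^{1/2})=o(1)$. As $g$ is balanced, partial summation gives $\mathcal M_0u_0=o(1)$ uniformly.

Now (6.6) yields $|Z_0|\ll P^{-2c}L^{2C_1}$. For large $C_0$ this contradicts (6.5). ∎

## 7. Divisor weights are tame

In this section $k\ge1$; note that $\theta_1=0$. Put
$$\nu_0(n)=\tau_k(n_{>W_1})\,(\log W_1/L)^{k-1}.$$
We use the following standard bound [HT, Theorem 01]. If $h\ge0$ is multiplicative, with $h(p)\le C$ and $h(p^j)\le Cp^{j/3}$, then
$$\sum_{n\le t}h(n)\ll_Ct\exp\Big(\sum_{p\le t}\frac{h(p)-1}p\Big).\tag{7.1}$$
In particular $\sum_{n\le t}\nu_0(n)\ll t$ for $t\le X^2$.

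**Proposition 12.** Fix $\ell\ge1$ and $\beta>0$. Let $g$ live at scale $Y/P^\ell$, with $|g|\ll\nu_0$ and $\Delta Y\ge L^{\theta_k+4\beta}$. Then $U^\ell g$ is tame, and $\|U^\ell g\|_2\le L^{k^2}$.

*Proof.* We have $|U^\ell g(n)|\ll L^{o(1)}2^{\#\{p\in\mathcal P:\,p\mid n\}}\nu_0(n)$, so (7.1) gives the norm bound. Also $\|U^\ell g\|_1\le\|g\|_1\ll1$.

**The majorant.** Let $\omega_i(n)$ count the primes dividing $n$ in $(W_i,W_{i+1}]$. Put
$$\varpi(n)=\mathbb E_{p_1,\dots,p_\ell}1_{p_i\text{ distinct}}\prod_ip_i1_{p_i\mid n}.$$
Let $m$ be a large fixed integer and $c=1/(10m)$. Define $\nu=\nu_1\nu_2\nu_3$ by
$$\nu_1=\varpi\,k^{\omega_1}\Big(\frac{\log W_1}{\log W_2}\Big)^{k-1},\qquad \nu_2=k^{\omega_2}1_{\omega_2\le(k+\beta/k)\log L}\Big(\frac{\log W_2}{\log W_3}\Big)^{k-1},$$
$$\nu_3(n)=\Big(\frac{\log W_3}L\Big)^{k-1}\sum_{r\mid n_{>W_3},\ r\le X^c}\mu^2(r)(k-1)^{\omega(r)},$$
where $0^0=1$. With $J=\lfloor L^{\theta_k+3\beta}\rfloor$ we have $\nu_2\le JL^{-\beta}$. This is where $\theta_k$ enters.

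Remove from $U^\ell g$ the tuples with a repeated prime, and the integers $n$ with $\nu_2(n)=0$. Both changes have $\|\cdot\|_1$ norm $o(1)$. For the second, use (7.1) and Rankin's trick with the weight $(1+\beta/k^2)^{\omega_2}$. The remaining function $g'$ satisfies $|g'|\ll\varpi\nu_0$. We claim that
$$\sum_{\nu(n)\ne0}\frac{|g'(n)|^2}{n\,\nu(n)}\ll1.\tag{7.2}$$

Let $s(n)$ be the least integer $s\ge1$ with $\prod_{p\mid n,\,p\le X^{1/s}}p\le X^c$. Fewer than $2s$ primes above $X^{1/s}$ divide $n$. So the sum defining $\nu_3$ is at least $k^{\omega(n_{>W_3})-2s(n)}$, and
$$\frac{|g'(n)|^2}{\nu(n)}\ll k^{2s(n)}\,\varpi(n)\,\nu_0(n)\,\frac{\tau_k(n_{>W_1})}{k^{\omega(n_{>W_1})}}.$$
For any fixed $A$,
$$1_{s(n)>s}\le e^{-Acs}\prod_{p\mid n,\ p\le X^{1/s}}p^{As/L},\qquad \sum_{p\le X^{1/s}}\frac{p^{As/L}-1}p\ll_A1.$$
Expand $\varpi$ and apply (7.1). The terms of (7.2) with $s(n)=s+1$ total $O_A(k^{2s}e^{-Acs})$. Taking $A$ large proves (7.2).

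We shall prove that for some constant $\bar\nu=O(1)$, and every range $x\asymp Y$,
$$\int_{x\asymp Y}\sup_{v,v'\in\Omega_x}\big|\mathbb A_x((\nu-\bar\nu)F_v\overline{F_{v'}})\big|\,d^*x=o(1).\tag{7.3}$$
This implies $\int\mathbb A_x(\nu|E_x|^2)\,d^*x=\bar\nu\|E\|^2+o(1)$ for every field $E$. Tameness then follows from (7.2) and Cauchy–Schwarz.

**A probability model.** Let $n$ be a uniformly random integer in $[Y/C,CY]$. Consider a product of boundedly many factors $\nu_i(n+h)$ with $h=O(J)$, at most $2m$ of them having $i=3$. We claim that its mean equals its mean for Haar-random $n\in\widehat{\mathbb Z}$, up to $O_A(L^{-A})$ for every $A$.

The factors with $i\le2$ form a function $\Psi$ of the set
$$\mathcal T=\{(h,p):\ W_1<p\le W_3,\ p\mid n+h\},$$
where $h$ runs over the shifts that occur. It satisfies $|\Psi(\mathcal T)|\le L^{O(1)}O(1)^{|\mathcal T|}$. Möbius inversion gives $\Psi(\mathcal T)=\sum_{\mathcal S\subset\mathcal T}c_{\mathcal S}$, with $|c_{\mathcal S}|\le L^{O(1)}O(1)^{|\mathcal S|}$.

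The terms with $|\mathcal S|>(\log L)^2$ total at most $2^{-(\log L)^2}L^{O(1)}O(1)^{|\mathcal T|}$. By Hölder's inequality they contribute $O_A(L^{-A})$ in both models. The other terms, multiplied by the factors $\nu_3$, form a linear combination of indicators of residue classes. The absolute values of its coefficients sum to at most $X^{1/2}$, and the two probabilities of each class differ by $O(1/Y)$. This proves the claim.

In the Haar model, different primes are independent. The means $\bar\nu_i$ are $O(1)$, and every fixed moment of $\nu_1$ and of $\nu_3$ is $(\log L)^{O(1)}$. Put $\bar\nu=\bar\nu_1\bar\nu_2\bar\nu_3$.

Take boundedly many distinct shifts $h_i=O(J)$. The vector $(1_{p\mid n+h_i})_i$ is within total variation $O(p^{-2})$ of a vector with independent entries, or $O(1/p)$ if $p$ divides some $h_i-h_j$. Consequently:

(∗) The sets of primes above $W$ dividing the $n+h_i$ are independent, up to total variation $O(\log J/W)$.

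**Removing $\nu_2\nu_3$.** Put $\xi=\nu_2\nu_3-\bar\nu_2\bar\nu_3$. Then $\mathbb E|\xi|^j\le L^{o(1)}(JL^{-\beta})^{j-1}$. For any deterministic $\phi$ with $|\phi|\le1$, we claim that
$$\mathbb E_n\Big|\frac1J\sum_{h\le J}(\nu_1\xi)(n+h)\phi(h)\Big|^{2m}\le L^{-\beta m+o(1)}.$$
Expand and pass to the model. Tuples in which some shift occurs only once are negligible, by (∗) with $W=W_2$ and Cauchy–Schwarz. Tuples with $j\le m$ distinct shifts contribute at most $L^{o(1)}J^{j-2m}(JL^{-\beta})^{2m-j}$. This proves the claim.

The sequences $h\mapsto(F_v\overline{F_{v'}})(n+h)$, $h\le J$, have a $1/J$-net of size $J^{O(1)}$. The net is independent of $n$, and the exponent is independent of $m$. To construct it, reduce $w(n+\cdot)$ modulo $\Lambda$ to a compact set and round its coefficients. For $m$ large, a union bound shows that the supremum of the normalised sum over these sequences has mean $o(1)$.

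**Removing $\nu_1$.** For each fixed $s$, the Gowers norm satisfies
$$\mathbb E_n\|\nu_1(n+\cdot)-\bar\nu_1\|_{U^s[J]}^{2^s}\ll(\log L)^{O(1)}(W_1^{-1/3}+J^{-1})=o(1).$$
Here (∗) with $W=W_1$ handles the cubes with distinct vertices, and the other cubes have proportion $O(1/J)$. In the same way, $J^{-1}\sum_{h\le J}\nu_1(n+h)-\bar\nu_1$ tends to $0$ in mean square.

Functions on $[J]$ with bounded mean absolute value and $U^s$ norm $o(1)$ have correlation $o(1)$ with all our nilsequences, if $s$ is large in terms of $G$ and $d$. This is [GT1, Corollary 11.6], combined with the lifting of polynomial to linear nilsequences in [GTZ, Appendix C].

Together these give
$$\mathbb E_n\sup_{v,v'}\Big|\frac1J\sum_{h\le J}\big((\nu-\bar\nu)F_v\overline{F_{v'}}\big)(n+h)\Big|=o(1).$$
Since $J=o(\Delta Y)$, averaging over $n\in I_x$ proves (7.3). ∎

## 8. Proofs of the main results

Let $f$ be one of the following functions:

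- $f=\lambda$, with $k=1$ and $\kappa=-1$;
- $f=f_T$ for some $T=X^{\gamma+o(1)}$, with $k\ge2$ and $\kappa=k$, where
$$f_T(n)=\Big(\frac{\log W_1}L\Big)^{k-1}\sum_{m\mid n_{>W_1}}\tau_{k-1}(m)\big(1-\gamma^{1-k}1_{m\le T}\big).$$

In both cases $|f|\ll\nu_0$.

**Lemma 13.** Let $Y$ be a scale and let $C$ be fixed. Then $f1_{[Y/C,CY]}$ is balanced. Moreover, for primes $p$ with $\log p\asymp\log L$,
$$\sum_{n\asymp Y}\frac{|f(pn)-\kappa f(n)|}n=o(1).$$

*Proof.* The second claim is trivial for $\lambda$. For $f_T$, the multiples of $p$ contribute $O(1/p)$. For other $n$ we have $f_T(pn)=f_T(n)+(k-1)f_{T/p}(n)$. The difference $f_T-f_{T/p}$ has mean absolute value $O((\log W_1)^{k-1}\log p/L)=o(1)$.

For the first claim, it suffices to show that $\sum_{n\le t}f(n)c(n_{\le W_2})=o(t)$ for $t\asymp Y$. Write $n=ab$ with $a=n_{\le W_2}$. The terms with $a>W_2^{\log L}$ are negligible, by (7.1) with the weight $a^{1/\log W_2}$.

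Let $\sum^*$ run over integers with no prime factor up to $W_2$, and let $V=\prod_{p\le W_2}(1-1/p)$. For $\log u\ge\sqrt L$,
$$\sum_{b\le u}^*\tau_j(b)=(1+o(1))\frac{V^ju(\log u)^{j-1}}{(j-1)!},\qquad\sum_{b\le u}^*\lambda(b)=o(Vu).$$
These follow from the classical unsifted estimates by convolution with the coefficients $h$ of $\prod_{p\le W_2}(1-p^{-s})^j$ and $\prod_{p\le W_2}(1+p^{-s})$ respectively, since $\sum_r|h(r)|r^{-1+1/\log W_2}\le(\log L)^{O(1)}$.

Consequently, for $k\ge 2$, $u=X^{1+o(1)}$ and $T'=X^{\gamma+o(1)}$, the sums
$$\sum_{b\le u}^*\tau_k(b)\qquad\text{and}\qquad\gamma^{1-k}\sum_{b\le u}^*\ \sum_{m\mid b,\ m\le T'}\tau_{k-1}(m)$$
are both asymptotic to $V^kuL^{k-1}/(k-1)!$. For either choice of $f$, it follows that
$$\sum_{b\le t/a}^*f(ab)=o\big(V^k(\log W_1)^{k-1}\tau_k(a_{>W_1})\,t/a\big).$$
Summing over $a$ and using Mertens' theorem gives $o(t)$. ∎

**Proposition 14.** Suppose $\theta>\theta_k$ and $Y=XL^{o(1)}$. For any fixed $G,\Gamma,F,d$,
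$$\int_{x\asymp Y}\sup_{v\in\Omega_x}|S_f(v)|\,d^*x=o(1).$$

*Proof.* Suppose not. By Lemma 7 there are primitive data and a generic field $E$ at scale $Y$ with $|f[E]|\gg1$ along a subsequence. Put $\beta=(\theta-\theta_k)/10$. Take $C_0>\beta$ as in Proposition 11, for these data and $C_1=k^2$.

For small fixed $\eta>0$, consider the ranges $(L^{\eta\beta},L^\beta]$ and $(L^{C_0},L^{C_0/\eta}]$, shrunk slightly to unions of dyadic intervals. Let $\omega'(n)$ and $\omega''(n)$ count the primes dividing $n$ in these ranges. By (7.1), restricting $f$ to $\omega'\omega''\ge1$ costs $O(\eta)$ in $\|\cdot\|_1$ at scale $Y$. The integers divisible by the square of one of these primes cost $o(1)$.

Put $g=f/((1+\omega')(1+\omega''))$. Ramaré's identity and Lemma 13 give
$$f[E]=\kappa^2\sum_{p,p'}\frac{(U_pU_{p'}g)[E]}{pp'}+O(\eta)+o(1),$$
where $p$ and $p'$ run over the two ranges.

Fix $\eta$ small. Since $\sum1/(pp')=O(1)$, there are dyadic intervals $(P,2P]$ and $(P',2P']$, with operators $U$ and $U'$, such that $UU'g$ correlates. We may restrict $g$ to an interval $n\asymp Y/(PP')$.

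We have $\Delta Y/P\ge L^{\theta_k+8\beta}\ge P^4$. So $U'g$ is tame, by Proposition 12. By Proposition 8, $U^\ell U'g=U'(U^\ell g)$ correlates for every fixed $\ell$.

Choose a fixed $\ell$ so large that $\Delta YP^{\ell-1}/P'\ge P'^{30}L^\theta$. By Proposition 12, $U^\ell g$ is tame and $\|U^\ell g\|_2\le L^{k^2}$. It is also balanced, by Lemma 13: balance is preserved by multiplication by bounded functions of $n_{\le W_2}$, and by $U_p$ for $p\le W_2$. Proposition 11 now says that $U'(U^\ell g)$ does not correlate, a contradiction. ∎

**The upper bounds in Theorems 1 and 2.** Take $\theta=\theta_k+\varepsilon/2$ and $\Delta=L^\theta/X$. For any $g$, any bounded $\phi$ and $x\in[X,2X]$,
$$\Big|\sum_{x<n\le x+H}g(n)\phi(n)\Big|\ll\int_x^{x+H}|\mathbb A_y(g\phi)|\,dy+\sum_{\operatorname{dist}(n,\{x,x+H\})\ll L^\theta}|g(n)|.$$
If $|g|$ has bounded mean, the last term integrates to $O(XL^\theta)=o(XH)$. So it suffices to prove the conclusion of Proposition 14 for $\lambda$ and for $L^{1-k}(\tau_k-\tau_k^*)$. The first case is done.

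For the second, split each divisor at $W_1$ to obtain the exact identity
$$L^{1-k}(\tau_k-\tau_k^*)=\sum_{a=a_{\le W_1}}\frac{\tau_{k-1}(a)}{a(\log W_1)^{k-1}}\,U_af_{X^\gamma/a}.$$
The weights sum to $O(1)$, and each $U_af_{X^\gamma/a}$ has $\|\cdot\|_1\ll1$ at scale $X$. By Rankin's trick, the weights with $a>W_1^{(\log L)^{1/4}}$ sum to $o(1)$. The other $a$ are $L^{o(1)}$, and for them we apply (2.2) and Proposition 14 with $Y=X/a$. ∎

**Optimality in Theorem 1.** Let $\gamma<1/k$ and $1\le H\le L^{\theta_k-\varepsilon}$, with $\varepsilon$ small. Let $\mathcal S$ be the set of $n=pm\in[3X/2,2X]$ with $p$ prime, $m\le X^\gamma$ and $\omega(m)\ge(k-\varepsilon/k)\log L$. On $\mathcal S$ we have
$$(\tau_k^*-\tau_k)(n)=(\gamma^{1-k}-k)\,\tau_k(m),\qquad \gamma^{1-k}>k.$$
The prime number theorem, with Rankin's trick for the condition on $\omega(m)$, gives $\sum_{\mathcal S}(\tau_k^*-\tau_k)\gg XL^{k-1}$.

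Integrate only over $x\in\bigcup_{n\in\mathcal S}[n-H,n)$, and use $\tau_k^*\ge0$. The integral in Theorem 1 is at least
$$H\sum_{n\in\mathcal S}(\tau_k^*-\tau_k)(n)-H\sum_{n\in\mathcal S}\ \sum_{0<|h|\le H}\tau_k(n+h).$$
On $\mathcal S$ we have $\tau_k(n)\ge L^{k\log k-\varepsilon/2}$. Henriot's bound [He] gives $\sum_{n\asymp X}\tau_k(n)\tau_k(n+h)\le XL^{2k-2+o(1)}$ for $0<|h|\le L^{O(1)}$. So the second term is at most
$$H^2XL^{k-1-\theta_k+\varepsilon/2+o(1)}=o(XHL^{k-1}).\qquad∎$$

**Proof of Corollary 3.** By the inverse theorem [GTZ], a bounded function with $U^s$ norm at least $\eta$ on an interval has correlation $\gg_{s,\eta}1$ with a nilsequence. That nilsequence has bounded degree and Lipschitz norm, and lies on one of finitely many nilmanifolds. Taking a finite net of Lipschitz functions and applying Theorem 2 on dyadic ranges, we obtain
$$\int_1^X\|\lambda\|_{U^s[x,x+H]}\,\frac{dx}x=o(\log X),\qquad H=(\log X)^\varepsilon,$$
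for every $s$ and every $\varepsilon>0$. By [MRTTZ, Proposition 1.7], this implies the logarithmic Chowla conjecture. By [T], that conjecture is equivalent to the logarithmic Sarnak conjecture. ∎
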